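# The Abelian/non-Abelian Correspondence over the Integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kalashnikov and Webb proved the Abelian/non-Abelian Correspondence for quiver flag zero loci with rational coefficients. We prove that it holds over the integers whenever the anticanonical class, as given by adjunction, is nef on the ambient space. Without this hypothesis infinitely many primes can occur in denominators. It follows that the mirror map has integer coefficients, both for Calabi–Yau quiver flag zero loci and for Calabi–Yau complete intersections of nef divisors in any smooth projective toric variety. For Fano quiver flag zero loci we bound the denominators of the J-function and prove that the regularised quantum period satisfies the Dwork congruences.

## 1. Introduction

This paper concerns the coefficient ring of the Abelian/non-Abelian Correspondence of Ciocan-Fontanine–Kim–Sabbah [CKS]. Kalashnikov [Ka] proved that the I-function of a quiver flag zero locus $X$ lies on Givental's cone, and deduced a formula for the J-function when $X$ is Fano. Webb [We] obtained this independently, together with a version for big I-functions of GIT quotients of vector spaces; for later developments see [CLS, CKo]. All of these results hold over $\mathbb Q$. The passage from $I$ to $J$ consists of a change of variables (the mirror map) and a change of frame, and both are built from series with unbounded denominators. Our main result, Theorem 4.2, says that both are defined over $\mathbb Z$ when $X$ is semipositive. It holds at every prime, in every dimension and Picard rank, and for the big I-function. Example 4.6 shows that semipositivity cannot be dropped, even if finitely many primes are inverted.

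One motivation is the integrality of mirror maps, which was conjectured by Lian and Yau and proved by them for certain hypersurfaces [LY]. Krattenthaler–Rivoal [KR] and Delaygue [De] treated large classes of series of factorial ratios, in one and several variables. Further toric cases are due to Beukers–Vlasenko [BV] and Ganatra–Hanlon–Hicks–Pomerleano–Sheridan [GHHPS], and crystalline methods apply at primes of good reduction of a geometric mirror family [KSV]. The coefficients of a non-Abelian I-function are not factorial ratios: already the leading term involves harmonic numbers. Corollary 4.3 proves integrality of the mirror map for all semipositive quiver flag zero loci, without using a mirror family.

A second motivation is the conjecture that regularised quantum periods of Fano manifolds are constant term series of Laurent polynomials [CCGGK]. Such a series satisfies the Dwork congruences if the origin is the only interior lattice point of the Newton polytope [SvS, MV]. Theorem 5.1 proves these congruences for Fano quiver flag zero loci, and so for all 749 period sequences found by Coates, Kalashnikov and Kasprzyk in the appendices to [Ka].

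We take the rational Correspondence as known. To prove integrality we factorise a $q$-analogue of the I-function over $\mathbb Z$ and compare its expansions at all roots of unity. Several ideas here have precedents:

- Such factorisations are used in quantum K-theory by Iritani–Milanov–Tonita [IMT].
- The behaviour at roots of unity is modelled on Givental–Tonita [GT], and is akin to the admissible series of Kontsevich–Soibelman [KS].
- Jockers–Mayr [JM] proposed K-theory as a source of integrality in mirror symmetry.
- For congruences derived from values at roots of unity, see [ABDJ, GZ].

No result from quantum K-theory is needed below.

## 2. Quiver flag zero loci

### 2.1. Quiver flag varieties and their Abelianizations

We recall what we need from [Cr, Ka]. A quiver flag variety is a GIT quotient $M=V/\!\!/G$, where $V$ is a space of quiver representations and $G=\prod_{i=1}^\rho \mathrm{GL}(r_i)$. It is a tower of Grassmannian bundles, and we may assume that every step has positive relative dimension. Its cohomology $H^*(M,\mathbb Z)$ is torsion-free and is generated by the Chern classes of the tautological bundles $W_i$. Write $x=(x_{ik})$ for their Chern roots and $W=\prod_i S_{r_i}$ for the Weyl group. Then $\mathbb Z[x]^W\to H^*(M,\mathbb Z)$ is surjective. Throughout, a class in $H^{2k}$ is said to have degree $k$.

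Let $T\subset G$ be the diagonal torus. The Abelianization $Y=V/\!\!/T$ is a smooth projective toric variety. The $x_{ik}$ form a basis of $H^2(Y,\mathbb Z)$, and $H^2(M,\mathbb Z)=H^2(Y,\mathbb Z)^W$. A class on $M$ is ample, or nef, if and only if it is so on $Y$ [Ka, §5.2]. Write $\mathrm{NE}$ for the set of integral classes in the Mori cone. By duality there is a map $\mathrm{NE}(Y)\to \mathrm{NE}(M)$, $d\mapsto\bar d$, with finite fibres.

A representation of $G$ gives a vector bundle $E\to M$, and its weights give classes $E_b\in H^2(Y,\mathbb Z)$. As in [Ka, §6.2], we assume that the $E_b$ are nef. A *quiver flag zero locus* is the smooth zero locus $j\colon X\hookrightarrow M$ of a regular section of $E$. Let $D_a$ be the toric divisors of $Y$, and set
$$c=\sum_a D_a-\sum_b E_b .$$
This is the class $c_1(M)-c_1(E)$, so $j^*c=c_1(X)$. We call $X$ *semipositive* if $c$ is nef, *Calabi–Yau* if $c=0$, and *Fano* if $c$ is ample. The last condition is the one imposed in the search in [Ka].

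### 2.2. Integral cohomology

Let $\Delta=\prod_i\prod_{k<l}(x_{ik}-x_{il})$, and let $H^*(Y)^-$ denote the classes on which $W$ acts by the sign character. For $b\in H^*(M)$, let $\tilde b$ be a $W$-invariant polynomial representing $b$. By Martin's theorems [Ma], the map $b\mapsto\Delta\tilde b$ is a well-defined isomorphism $H^*(M,\mathbb Q)\to H^*(Y,\mathbb Q)^-$, and
$$\int_M b=\pm\frac1{|W|}\int_Y\Delta^2\,\tilde b .$$

**Proposition 2.1.** *The map $b\mapsto \Delta\tilde b$ restricts to an isomorphism $H^*(M,\mathbb Z)\to H^*(Y,\mathbb Z)^-$.*

*Proof.* If $b$ is integral then so is $\Delta\tilde b$. Conversely, suppose that $\Delta\tilde b$ is integral. There is a monomial $u$ such that $\Delta=\sum_{w\in W}\operatorname{sgn}(w)\,w(u)$. For $b'\in H^*(M,\mathbb Z)$, choose $\tilde b'\in\mathbb Z[x]^W$. Then
$$\int_M bb'=\pm\frac1{|W|}\int_Y(\Delta\tilde b)\,\Delta\tilde b'=\pm\int_Y(\Delta\tilde b)\,u\,\tilde b'\in\mathbb Z .$$
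By Poincaré duality, $b$ is integral. ∎

## 3. The toric case

We first prove an integrality theorem for toric varieties. It concerns the whole Birkhoff factorisation, because the mirror map of $X$ is read off from the action on $\Delta$ and not on $1$.

### 3.1. Statement

In this section $Y$ is any smooth projective toric variety, with toric divisors $D_a$, and $x=(x_1,\dots,x_\ell)$ is a basis of $H^2(Y,\mathbb Z)$. Fix nef classes $E_b$, a class $\epsilon\in H^2(Y,\mathbb Z)$, and finitely many homogeneous polynomials $\phi_i\in\mathbb Z[x]$. Put $c=\sum D_a-\sum E_b$ and $t(x)=\sum_i t_i\phi_i(x)$.

For a torsion-free abelian group $A$, let $A\langle\!\langle Q,t\rangle\!\rangle$ denote the group of formal series
$$\sum_{d\in\mathrm{NE}(Y)}\ \sum_{k}a_{d,k}\,Q^d\,\frac{t^k}{k!},\qquad a_{d,k}\in A,$$
where $k$ is a multi-index. This is a ring if $A$ is. We call the expressions $Q^dt^k/k!$ *monomials*. The divided powers are those that always occur in Gromov–Witten generating functions.

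For a divisor class $D$ and $k\in\mathbb Z$ put
$$[D]_k=\frac{\prod_{l\le k}(D+lz)}{\prod_{l\le0}(D+lz)}.$$
Write $x+dz$ for the tuple $(x_i+(x_i\cdot d)z)_i$. For $d\in\mathrm{NE}(Y)$ and $\gamma\in\mathbb Z[x]$, define
$$I_d(z)=(-1)^{\epsilon\cdot d}\,\frac{\prod_b[E_b]_{E_b\cdot d}}{\prod_a[D_a]_{D_a\cdot d}},\qquad
I^Y_\gamma=\sum_{d\in \mathrm{NE}(Y)}Q^d\,\gamma(x+dz)\,e^{t(x+dz)/z}\,I_d(z).$$
Then $I^Y_\gamma\in H^*(Y,\mathbb Q)[z^{\pm1}]\langle\!\langle Q,t\rangle\!\rangle$.

Choose homogeneous $e_i\in\mathbb Z[x]$ that represent a basis of $H^*(Y,\mathbb Z)$, and let $\mathbf I$ be the operator $e_i\mapsto I^Y_{e_i}$. It is the identity at $Q=t=0$. By induction on monomials it has a unique Birkhoff factorisation
$$\mathbf I=S\,\Upsilon,\qquad S=\mathrm{Id}+S_1z^{-1}+S_2z^{-2}+\cdots,$$
in which the coefficients of $\Upsilon$ are polynomial in $z$ and both factors are the identity at $Q=t=0$.

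**Theorem 3.1.** *Suppose that $c$ is nef.*

(a) *For every $\gamma\in\mathbb Z[x]$ we have $S^{-1}I^Y_\gamma\in H^*(Y,\mathbb Z)[z]\langle\!\langle Q,t\rangle\!\rangle$.*

(b) *There are $N_d\in\operatorname{End}H^*(Y,\mathbb Z)$ and $N\in\operatorname{End}H^*(Y,\mathbb Z)\langle\!\langle Q,t\rangle\!\rangle$ such that*
$$S_1=N-\sum_{d\ne0,\ c\cdot d=0}N_d\log(1-Q^d),$$
*and $N|_{t=0}$ involves only the $Q^d$ with $c\cdot d>0$.*

### 3.2. A $q$-analogue of the I-function

Let $P^D\in K(Y)$ be the class of $\mathcal O(-D)$, and let $P_i=P^{x_i}$. We use three standard facts.

**(T1)** We have $K(Y)=\mathbb Z[P_1^{\pm1},\dots,P_\ell^{\pm1}]/(r_C)$, where $C$ runs over the primitive collections of the fan and $r_C=\prod_{a\in C}(1-P^{D_a})$ [VV].

**(T2)** For each $C$ there is a non-zero $\beta_C\in\mathrm{NE}(Y)$ with $D_a\cdot\beta_C=1$ for $a\in C$ and $D_a\cdot\beta_C\le0$ for $a\notin C$ [Ba]. If $d\in H_2(Y,\mathbb Z)$ is not in $\mathrm{NE}(Y)$, then $\{a: D_a\cdot d<0\}$ contains a primitive collection. (Otherwise this set lies in a maximal cone $\sigma$, and every nef class is a non-negative combination of the $D_a$ with $a\notin\sigma$.)

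**(T3)** Let $F^k\subset K(Y)$ consist of the classes whose Chern character vanishes in degrees less than $k$. Since $H^*(Y,\mathbb Z)$ is torsion-free, $\mathrm{ch}_k$ identifies $F^k/F^{k+1}$ with $H^{2k}(Y,\mathbb Z)$.

For $\gamma\in\mathbb Z[x]$ put $\gamma^\sharp=\gamma(1-P_1,\dots,1-P_\ell)$, and put $t^\sharp=\sum t_i\phi_i^\sharp$. By (T3), the $e_i^\sharp$ form a basis of $K(Y)$.

Let $\mathbb A=\mathbb Z[q^{\pm1},(1-q^m)^{-1}:m\ge1]$, and let $\mathbb A_-\subset\mathbb A$ consist of the functions that are regular at $q=0$ and vanish at $q=\infty$. The denominators have leading and constant coefficients $\pm1$, so division with remainder gives
$$\mathbb A=\mathbb Z[q^{\pm1}]\oplus\mathbb A_- .\tag{1}$$

Write $Pq^d$ for $(P_iq^{x_i\cdot d})_i$. Define
$$\langle D\rangle_k=\frac{\prod_{l\le k}(1-P^Dq^l)}{\prod_{l\le0}(1-P^Dq^l)},\qquad
\mathcal I_d=(-P^\epsilon)^{\epsilon\cdot d}\,q^{\binom{\epsilon\cdot d}{2}}\,\frac{\prod_b\langle E_b\rangle_{E_b\cdot d}}{\prod_a\langle D_a\rangle_{D_a\cdot d}} .$$
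Since $1-P^D$ is nilpotent, $\mathcal I_d\in K(Y)\otimes\mathbb A$. For a Laurent polynomial $f\in\mathbb Z[P^{\pm1}]$ set
$$\mathcal I[f]=\sum_{d\in\mathrm{NE}(Y)}Q^d\,f(Pq^d)\,\exp\Big(\frac{t^\sharp(Pq^d)}{1-q}\Big)\,\mathcal I_d ,$$
and extend this linearly over functions of $q$ and $t$.

By (1) and induction on monomials, the operator $e_i^\sharp\mapsto\mathcal I[e_i^\sharp]$ factors uniquely as $\mathcal S\,\mathcal U$, where
$$\mathcal S-\mathrm{Id}\in\big(\operatorname{End}K(Y)\otimes\mathbb A_-\big)\langle\!\langle Q,t\rangle\!\rangle,\qquad
\mathcal U\in\operatorname{End}K(Y)[q^{\pm1}]\langle\!\langle Q,t\rangle\!\rangle ,$$
and both factors are the identity at $Q=t=0$. This factorisation is integral by construction.

**Proposition 3.2.** *For every $f\in\mathbb Z[P^{\pm1}]$ we have $\mathcal S^{-1}\mathcal I[f]\in K(Y)[q^{\pm1}]\langle\!\langle Q,t\rangle\!\rangle$.*

*Proof.* Fix a primitive collection $C$ and put $\beta=\beta_C$. We claim that there is $g\in\mathbb Z[P^{\pm1},q^{\pm1}]$ such that
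$$r_C(Pq^d)\,\mathcal I_d=g(Pq^{d-\beta},q)\,\mathcal I_{d-\beta}$$
for all $d\in\mathrm{NE}(Y)$, where the right-hand side means zero if $d-\beta\notin\mathrm{NE}(Y)$.

Indeed, $r_C(Pq^d)$ changes $\langle D_a\rangle_{D_a\cdot d}$ into $\langle D_a\rangle_{D_a\cdot(d-\beta)}$ for $a\in C$. The other factors of $\mathcal I_d$ are those of $\mathcal I_{d-\beta}$ multiplied by Laurent polynomials in $Pq^{d-\beta}$ and $q$. This is because $D_a\cdot\beta\le0$ for $a\notin C$ and $E_b\cdot\beta\ge0$. If $d-\beta\notin\mathrm{NE}(Y)$ then, by (T2), the left-hand side is divisible by some $r_{C'}(P)$ and so vanishes.

It follows that $\mathcal I[r_Cf]=Q^{\beta}\,\mathcal I[f']$, where
$$f'=g\cdot f(Pq^\beta)\cdot\exp\Big(\frac{t^\sharp(Pq^\beta)-t^\sharp(P)}{1-q}\Big)\in\mathbb Z[P^{\pm1},q^{\pm1}]\langle\!\langle t\rangle\!\rangle .$$
By (T1), any $f$ is an integer combination of the $e_i^\sharp$ plus an element of the ideal $(r_C)$. Iterating, we express $\mathcal I[f]$ as a $\mathbb Z[q^{\pm1}]\langle\!\langle Q,t\rangle\!\rangle$-linear combination of the $\mathcal I[e_i^\sharp]=\mathcal S\,\mathcal Ue_i^\sharp$. The process converges because each step introduces a factor $Q^{\beta_C}$. ∎

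### 3.3. Expansions at roots of unity

Let $\zeta$ be a root of unity of order $m\ge1$. To *expand at $\zeta$* is to apply the Chern character and substitute $q=\zeta e^{-z}$. This maps $K(Y)\otimes\mathbb A$ into $H^*(Y,\mathbb C)(\!(z)\!)$. For $\gamma\in\mathbb Z[x]$ define the following expanded series:
$$\Phi^1_\gamma=\sum_dQ^d\gamma(x+dz)\exp\Big(\frac{t^\sharp(Pq^d)}{1-q}\Big)\mathcal I_d,\qquad
\Phi^\zeta_\gamma=\sum_dQ^{md}\,\gamma(x+mdz)\,\mathcal I_{md}\quad(m>1).$$

**Proposition 3.3.** *In the expansion at $\zeta$:*

(a) *$\mathcal S^{-1}\Phi_\gamma^\zeta$ contains no negative powers of $z$;*

(b) *$\mathcal I_{md}$ is the product of $I_d(mz)$ and a power series in $x$ and $z$ with constant term $m^{-c\cdot d}$.*

*Proof.* (a) Regard $P$ as a coordinate on $(\mathbb C^*)^\ell$, and let $n$ be large. Choose $f\in\mathbb C[P^{\pm1}]$ that agrees with $\gamma(-\log P)$ to order $n$ at the identity and vanishes to order $n$ at every other $m$-torsion point. The expansion of $Pq^d$ is $\zeta^de^{-x-dz}$. So, modulo $z^{n-\dim Y}$, the expansion of $f(Pq^d)$ is $\gamma(x+dz)$ if $m$ divides $d$, and is zero otherwise.

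If $m>1$, replace $f$ by $f\exp(-t^\sharp/(1-q))$, whose coefficients are regular at $q=\zeta$. Then in both cases each coefficient of $\mathcal I[f]$ converges $z$-adically to the corresponding coefficient of $\Phi^\zeta_\gamma$ as $n\to\infty$. Now apply Proposition 3.2.

(b) If $m$ divides $l$, then $1-P^Dq^l$ is $D+lz$ times a power series with constant term $1$. Otherwise it has constant term $1-\zeta^l$. Since $\prod_{l=1}^{m-1}(1-\zeta^l)=m$, the series $\langle D\rangle_{mk}$ is $[D]_k|_{z\mapsto mz}$ times a power series with constant term $m^k$, for every $k\in\mathbb Z$. Finally $\prod_{l=0}^{m-1}(-\zeta^l)=-1$, which gives
$$(-1)^{mk}\zeta^{\binom{mk}{2}}=(-1)^k .\tag{2}$$
Taking $k=\epsilon\cdot d$ accounts for the sign. ∎

We now grade all series by setting
$$\deg z=1,\qquad\deg Q^d=c\cdot d,\qquad \deg t_i=1-\deg\phi_i .$$
An endomorphism of $H^*(Y)$ has degree $k$ if it raises degrees by $k$. Then $\mathbf I$, $S$ and $\Upsilon$ are homogeneous of degree $0$. Say that a series has *order $\ge k$* if all of its homogeneous terms have degree at least $k$. For an operator of order $\ge0$, let $\mathrm{gr}$ denote its part of degree $0$. This operation is multiplicative.

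Assume from now on that $c$ is nef. For a series $A$, let $A^\circ$ be the result of setting $t=0$ and deleting all $Q^d$ with $c\cdot d>0$. This operation is also multiplicative.

**Proposition 3.4.** *The expansion of $\mathcal S$ at any $\zeta$ has order $\ge0$, and*
$$\mathrm{gr}\,\mathcal S=\begin{cases}S& m=1,\\ S^\circ(Q^m,mz)&m>1.\end{cases}$$
*Moreover, let $\mu\ne1$ be a monomial of degree $w$, and write the coefficient of $\mu$ in $\mathcal S$ in partial fractions:*
$$\mathcal S_\mu=\sum_\zeta\sum_{l\ge1}\frac{B_{\zeta,l}}{(1-q/\zeta)^l}.\tag{3}$$
*Then $B_{\zeta,l}$ has order $\ge l-w$, and its part of degree $l-w$ is the coefficient of $\mu z^{-l}$ in $\mathrm{gr}\,\mathcal S$ at $\zeta$.*

*Proof.* Let $\Phi^\zeta$ be the operator $e_i\mapsto\Phi^\zeta_{e_i}$. By Proposition 3.3(b), its term in $Q^{md}$ has order $\ge(m-1)\,c\cdot d$. This is non-negative because $c$ is nef. Thus $\Phi^\zeta$ has order $\ge0$, with
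$$\mathrm{gr}\,\Phi^1=\mathbf I,\qquad \mathrm{gr}\,\Phi^\zeta=\mathbf I^\circ(Q^m,mz)\quad(m>1).$$
By Proposition 3.3(a) we have $\Phi^\zeta=\mathcal S R^\zeta$, where $R^\zeta$ has no negative powers of $z$ and is the identity at $Q=t=0$.

We show by induction on $\mu$, simultaneously for all $\zeta$, that $\mathcal S_\mu$ and $R^\zeta_\mu$ have order $\ge-w$. Comparing coefficients of $\mu$ in $\Phi^\zeta=\mathcal SR^\zeta$ shows that $\mathcal S_\mu+R^\zeta_\mu$ has order $\ge-w$. Hence so does the polar part of $\mathcal S_\mu$ at each $\zeta$. As $1-q/\zeta=z+O(z^2)$, descending induction on $l$ shows that $B_{\zeta,l}$ has order $\ge l-w$.

Now expand (3) at $\zeta$. The terms belonging to other roots of unity are regular there, so they have order $\ge1-w$. Thus $\mathcal S_\mu$ has order $\ge-w$, and its part of degree $-w$ comes only from the leading parts of the terms $B_{\zeta,l}z^{-l}$. It follows that $R_\mu^\zeta$ has order $\ge-w$, which completes the induction.

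We have also seen that $\mathrm{gr}\,\mathcal S-\mathrm{Id}$ involves only negative powers of $z$. So $\mathrm{gr}\,\Phi^\zeta=\mathrm{gr}\,\mathcal S\cdot\mathrm{gr}\,R^\zeta$ is the Birkhoff factorisation of $\mathrm{gr}\,\Phi^\zeta$. The formula for $\mathrm{gr}\,\mathcal S$ follows from uniqueness. ∎

### 3.4. Proof of Theorem 3.1

(a) We may assume that $\gamma$ is homogeneous, of degree $g$. Expand at $\zeta=1$. Then $\mathcal I[\gamma^\sharp]$ has order $\ge g$, and its part of degree $g$ is $I^Y_\gamma$. By Proposition 3.4, the series $\mathcal S^{-1}\mathcal I[\gamma^\sharp]$ has order $\ge g$, and its part of degree $g$ is $S^{-1}I^Y_\gamma$.

Let $\mu$ be a monomial of degree $w$. By Proposition 3.2, the coefficient of $\mu$ in this series can be written as $\sum_{l\ge0}u_l(1-q)^l$ with $u_l\in K(Y)$. Induction on $l$ gives $u_l\in F^{g-w-l}$. So the coefficient of $\mu$ in $S^{-1}I^Y_\gamma$ is $\sum_l\mathrm{ch}_{g-w-l}(u_l)z^l$. This is integral by (T3).

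(b) Let $\mu\neq1$ have degree $w$, and let $B$ be the coefficient of $q^1$ in the Taylor expansion of $\mathcal S_\mu$ at $q=0$. Elements of $\mathbb A_-$ have integer Taylor coefficients, so $B\in\operatorname{End}K(Y)$. By (3),
$$B=\sum_{\zeta}\sum_{l\ge 1}l\,\zeta^{-1}B_{\zeta,l}.$$
Thus $B$ has order $\ge1-w$. By (T3), its part $\bar B$ of degree $1-w$ is an endomorphism of $H^*(Y,\mathbb Z)$.

Only the terms with $l=1$ contribute to $\bar B$, and Proposition 3.4 computes them. Unless $\mu=Q^d$ with $c\cdot d=0$, only $\zeta=1$ contributes, and $\bar B$ is the coefficient of $\mu$ in $S_1$. These coefficients make up $N$.

Suppose that $\mu=Q^d$ with $c\cdot d=0$, and write $S_{1,d}$ for the coefficient of $Q^d$ in $S_1$. The sum of the primitive $m$th roots of unity is the Möbius function $\operatorname{M\ddot ob}(m)$, so
$$N_d:=\bar B=\sum_{m\mid d}\frac{\operatorname{M\ddot ob}(m)}{m}\,S_{1,d/m}.$$
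Möbius inversion gives $S_{1,d}=\sum_{m\mid d}N_{d/m}/m$, as required. ∎

## 4. The integral Abelian/non-Abelian Correspondence

We return to a quiver flag zero locus $X\subset M$, with $Y$ the Abelianization of $M$. Novikov variables are now indexed by $\beta\in\mathrm{NE}(M)$, and curve classes on $X$ are pushed forward to $M$.

### 4.1. The Correspondence over $\mathbb Q$

Let $J_X(\tau)=1+\tau z^{-1}+O(z^{-2})$ be the J-function of $X$, and define an operator $S_X(\tau)=\mathrm{Id}+O(z^{-1})$ by
$$S_X(\tau)\,a=z\,\partial_aJ_X(\tau).$$
Up to the sign of $z$, the tangent spaces to Givental's cone $\mathcal L_X$ are the spaces $S_X(\tau)H^*(X)[z]$ [Gi].

Choose homogeneous $\phi_0=1,\phi_1,\dots\in\mathbb Z[x]^W$ that represent a basis of $H^*(M,\mathbb Z)$, and take $\epsilon=\sum_i(r_i-1)c_1(W_i)$. For $\gamma\in\mathbb Z[x]^W$ define
$$I_\gamma=\sum_{d\in\mathrm{NE}(Y)}Q^{\bar d}\,\gamma(x+dz)\,e^{t(x+dz)/z}\,\frac{\Delta(x+dz)}{\Delta(x)}\,I_d(z).$$
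That is, $I_\gamma$ is the $H^*(M,\mathbb Q)$-valued series that corresponds, under Martin's isomorphism, to $I^Y_{\Delta\gamma}$ with $Q^d$ replaced by $Q^{\bar d}$. The usual product of $[\alpha]_{\alpha\cdot d}$ over the roots $\alpha$ of $G$ equals $(-1)^{\epsilon\cdot d}\Delta(x+dz)/\Delta(x)$. So $I:=I_{\phi_0}$ is the big I-function of $X$, and $z\,\partial I/\partial t_i=I_{\phi_i}$.

**Theorem 4.1** (Kalashnikov, Webb). *The family $(-z)\,j^*I(t,-z)$ lies on $\mathcal L_X$.*

For $t=0$ this is the main theorem of [Ka]. For general $t$ it follows from [We, Corollary 6.3.1] and [CK, Theorem 3.3], in their twisted form, together with [Co, Theorem 1.1]; see also [CLS, §1].

### 4.2. The Correspondence over $\mathbb Z$

**Theorem 4.2.** *Let $X$ be a semipositive quiver flag zero locus. There are a class $\tau\in H^*(M,\mathbb Q)\langle\!\langle Q,t\rangle\!\rangle$ and, for each $\gamma\in\mathbb Z[x]^W$, an element $\Upsilon_\gamma$ such that*
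$$j^*I_\gamma=S_X(j^*\tau)\,j^*\Upsilon_\gamma$$
*and the following hold.*

(a) *Each $\Upsilon_\gamma$ lies in $H^*(M,\mathbb Z)[z]\langle\!\langle Q,t\rangle\!\rangle$. The $\Upsilon_{\phi_i}$ form a basis of this module over $\mathbb Z[z]\langle\!\langle Q,t\rangle\!\rangle$.*

(b) *There are $n_\beta\in H^2(M,\mathbb Z)$ and $\tau'\in H^*(M,\mathbb Z)\langle\!\langle Q,t\rangle\!\rangle$ such that*
$$\tau=\tau'-\sum_{\beta\ne0,\ c\cdot\beta=0}n_\beta\log(1-Q^\beta),$$
*and $\tau'|_{t=0}$ involves only the $Q^\beta$ with $c\cdot\beta>0$.*

Thus the hypergeometric series $j^*I_\gamma$ and the derivatives $z\partial_aJ_X$, $a\in j^*H^*(M,\mathbb Z)$, span the same module over $\mathbb Z[z]\langle\!\langle Q,t\rangle\!\rangle$. By the Divisor Equation, the logarithms in (b) amount to an integral change of Novikov variables.

*Proof.* Apply Theorem 3.1 to $Y$. Part (a) shows that the $I^Y_\gamma$ span $S\cdot H^*(Y,\mathbb Z)[z]\langle\!\langle Q,t\rangle\!\rangle$. For $a\in H^*(Y,\mathbb Z)$, the series $Sa$ is the unique element of this module of the form $a+O(z^{-1})$.

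The Weyl group acts on $H^*(Y)$ and on the Novikov variables of $Y$. It permutes the $D_a$ and the $E_b$, and it fixes $\epsilon$ and $t(x)$. So $w\in W$ sends $I^Y_\gamma$ to $I^Y_{w\gamma}$, and therefore $S$ is equivariant. After the substitution $Q^d\mapsto Q^{\bar d}$, the coefficients of $S$ commute with $W$ and so preserve $H^*(Y)^-$. Restricting to this subspace, we regard $S$ as an operator on $H^*(M)$. Set
$$\Upsilon_\gamma=S^{-1}I_\gamma,\qquad\tau=S_1(1).$$
Theorem 3.1 and Proposition 2.1 now give (a) and (b). The $\Upsilon_{\phi_i}$ form a basis because they reduce to the $\phi_i$ at $Q=t=0$. The classes $n_\beta$ lie in $H^2$ because $\tau$ is homogeneous of degree $1$.

It remains to compare $S$ with $S_X$. By Theorem 4.1, the series $j^*I_{\phi_i}$ all lie in one tangent space $S_X(\sigma)H^*(X)[z]$. For $a\in H^*(M)$, the series $Sa$ is a combination of the $I_{\phi_i}$ with coefficients polynomial in $z$, so $j^*Sa$ lies in the same tangent space. It has the form $j^*a+O(z^{-1})$, and hence
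$$j^*Sa=S_X(\sigma)\,j^*a .$$
Taking $a=1$ shows that $\sigma=j^*\tau$. ∎

For semipositive $X$, homogeneity gives
$$I|_{t=0}=F+(C+G)\,z^{-1}+O(z^{-2}),$$
where $F,C\in\mathbb Q[[Q]]$ and $G\in H^2(M,\mathbb Q)[[Q]]$.

**Corollary 4.3.** *Let $X$ be a semipositive quiver flag zero locus. Then $F$ and $C$ have integer coefficients. The mirror map is*
$$Q^\alpha\longmapsto Q^\alpha\exp(\alpha\cdot G/F)=Q^\alpha\prod_{\beta\neq0,\ c\cdot\beta=0}(1-Q^\beta)^{-n_\beta\cdot\alpha},$$
*and it is an automorphism of $\mathbb Z[[Q]]$.*

*Proof.* Set $t=0$. The series $\Upsilon_{\phi_0}$ has degree $0$, and all remaining variables have non-negative degree, so it is a scalar. From $I=S\Upsilon_{\phi_0}$ we get $\Upsilon_{\phi_0}=F$ and $\tau=(C+G)/F$. Here $C/F$ involves only classes with $c\cdot\beta=1$, and $G/F$ only classes with $c\cdot\beta=0$. Now apply Theorem 4.2. The map is invertible over $\mathbb Z$ because it multiplies each $Q^\alpha$ by an integral series with constant term $1$. ∎

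**Remark 4.4.** Theorem 3.1 holds for every smooth projective toric variety $Y$. Taking $M=Y$, $\Delta=1$ and $\epsilon=0$ in the arguments above proves Corollary 4.3 for every semipositive complete intersection of nef divisors in such a variety.

### 4.3. Examples

**Example 4.5.** Let $X$ be the Calabi–Yau threefold of type $(1,1,3)$ in the Grassmannian of planes in $\mathbb C^5$, and let $h$ be the Plücker class. Its Picard–Fuchs equation [BCKS] gives
$$F=1+18Q+1710Q^2+246960Q^3+\cdots,\qquad G/F=\big(75Q+\tfrac{13797}2Q^2+1004623Q^3+\cdots\big)h .$$
Thus $n_1=75h$, $n_2=6861h$ and $n_3=1004598h$.

**Example 4.6.** Theorem 4.1 needs no hypothesis on $c$, but Theorem 4.2 does. Let $X$ be a quintic surface in $\mathbb P^3$, so that $\deg Q=-1$. Set $t=0$ and work modulo $x^3$. Then
$$I=\sum_{d\ge0}Q^dz^df_d(x/z),\qquad f_d(y)=\frac{\prod_{l=1}^{5d}(5y+l)}{\prod_{l=1}^d(y+l)^4},$$
and $f_1=120+890y+1345y^2+\cdots$. By homogeneity $S-\mathrm{Id}$ raises degrees by at least $2$, so $S$ is multiplication by $1+1345\,Qx^2/z$.

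Let $p$ be a prime. The coefficient of $Q^pz^{p-2}x^2$ in $S^{-1}I$ is the coefficient of $y^2$ in $f_p$, minus the integer $1345f_{p-1}(0)$. Separating the factors with $p\mid l$ gives
$$f_p(y)=p\,f_1(y/p)\,u(y),$$
where $u$ is a unit in $\mathbb Z_p[[y]]$. So this coefficient has $p$-adic valuation $-1$ for every prime $p\ne5,269$.

## 5. Fano quiver flag zero loci

### 5.1. The J-function and the quantum period

Suppose that $X$ is Fano, and set $t=0$. Then $F=1$ and $G=0$, and we have Kalashnikov's formula $J_X(0)=e^{-C/z}j^*I$. Write
$$J_X(0)=\sum_\beta\sum_{i\ge0}Q^\beta z^{-c\cdot\beta-i}J_{\beta,i},\qquad J_{\beta,i}\in H^{2i}(X,\mathbb Q).$$
The regularised quantum period of $X$ is
$$\widehat G(s)=\sum_k\alpha_ks^k,\qquad \alpha_k=k!\sum_{c\cdot\beta=k}J_{\beta,0}.$$
For any series in $s$, a subscript $<n$ denotes its truncation to degrees less than $n$. Let $L_k=\operatorname{lcm}(1,\dots,k)$.

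**Theorem 5.1.** *Let $X$ be a Fano quiver flag zero locus.*

(a) *If $c\cdot\beta=k\geq 1$, then $k!\,L_k^{\,i}\,J_{\beta,i}\in j^*H^{2i}(M,\mathbb Z)$.*

(b) *There are $A_k(q)\in\mathbb Z[q^{\pm1}]$, with $A_0=1$, such that*
$$A_{mk+l}(\zeta)=\alpha_k\,A_l(\zeta)$$
*whenever $\zeta$ is a root of unity of order $m$ and $0\le l<m$. In particular $A_k(1)=\alpha_k$.*

(c) *For every prime $p$ and all $n,r\ge1$,*
$$\frac{\widehat G(s)}{\widehat G(s^p)}\equiv\frac{\widehat G_{<np^r}(s)}{\widehat G_{<np^{r-1}}(s^p)}\pmod{p^r}
\qquad\text{and}\qquad\alpha_{np^r}\equiv\alpha_{np^{r-1}}\pmod{p^r}.$$

### 5.2. Proof of Theorem 5.1

Substitute $Q^d\mapsto Q^{\bar d}$ in the series of §3, and write
$$\mathcal I[\Delta^\sharp]=\sum_\beta Q^\beta\mathcal J_\beta .$$
The $\mathcal J_\beta$ are anti-invariant elements of $K(Y)\otimes\mathbb A$. As in the proof of Theorem 4.2, but using Proposition 3.2, we see that $\mathcal S$ commutes with $W$.

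Expand at a root of unity $\zeta$ of order $m$. By Proposition 3.3(a), the series $\mathcal S^{-1}\Phi^\zeta_{\Delta\phi_v}$ lie in $H^*(Y,\mathbb C)^-[[z]][[Q]]$. They form a basis of this module, since they reduce to the $\Delta\phi_v$ at $Q=0$. Proposition 3.2 therefore gives
$$\mathcal I[\Delta^\sharp]=\sum_vb_v(Q,z)\,\Phi^\zeta_{\Delta\phi_v},\qquad b_v\in\mathbb C[[z]][[Q]].\tag{4}$$

Let $\delta=\deg\Delta$. The series $\Phi^\zeta_{\Delta\phi_v}$ involves only the monomials $Q^{m\beta'}$. By Proposition 3.3(b), the component in $H^{2(\delta+i)}(Y)$ of the coefficient of $Q^{m\beta'}$ is
$$O\big(z^{\deg\phi_v-c\cdot\beta'-i}\big).\tag{5}$$

Write $(q)_k=(1-q)\cdots(1-q^k)$. As in the proof of Proposition 3.3(b),
$$(q)_{mk+l}=k!\,(m^2z)^k\,(\zeta)_l+O(z^{k+1})\qquad(0\le l<m).\tag{6}$$

**Proof of (a).** Let $u\in\mathbb A$ be the coordinate of $\mathcal J_\beta$ along a basis element $e^\sharp$ with $\deg e=\delta+i$. It is a linear combination of components of $\mathrm{ch}\,\mathcal J_\beta$ of degree at most $\delta+i$. By (4) and (5), it has a pole of order at most $\lfloor k/m\rfloor+i$ at $\zeta$. If $m>k$ it has no pole at $\zeta$, because $c$ is ample and so only $\beta'=0$ contributes.

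Let $\Lambda_k(q)$ be the product of the first $k$ cyclotomic polynomials. Then $(q)_k\Lambda_k^iu$ has no poles at roots of unity, so it lies in $\mathbb Z[q^{\pm1}]$ by (1).

Define $I_{\beta,i}\in H^{2i}(M,\mathbb Q)$ from $I$ in the same way that $J_{\beta,i}$ was defined from $J_X(0)$. At $\zeta=1$ we have $\Lambda_k=\pm L_kz+O(z^2)$, and the coefficient of $z^{-k-i}$ in $u$ is the coordinate of $\Delta\tilde I_{\beta,i}$ along $e$. Evaluating at $q=1$ and using Proposition 2.1 gives
$$k!\,L_k^{\,i}\,I_{\beta,i}\in H^{2i}(M,\mathbb Z).$$
The series $C$ has integer coefficients and is supported on $c\cdot\beta=1$. Multiplication by $e^{-C/z}$ therefore preserves these bounds, because binomial coefficients are integers and $L_{k'}$ divides $L_k$ for $k'\le k$.

**Proof of (b).** Let $\omega\colon H^*(Y,\mathbb C)^-\to\mathbb C$ send $\Delta\tilde b$ to the component of $b$ along $1$. By (T3) and Proposition 2.1, $\omega\circ\mathrm{ch}$ takes integer values on anti-invariant elements of $K(Y)$. Put
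$$a_k(q)=\sum_{c\cdot\beta=k}\omega(\mathrm{ch}\,\mathcal J_\beta)\in\mathbb A,\qquad \bar a_k=\sum_{c\cdot\beta=k}I_{\beta,0}.$$

Apply $\omega$ to (4) and substitute $Q^\beta=s^{c\cdot\beta}$. By Proposition 3.3(b), the coefficient of $s^{mk}$ in $\omega(\Phi^\zeta_\Delta)$ is $\bar a_k(m^2z)^{-k}+O(z^{1-k})$. By (5), no other coefficient of any $\omega(\Phi^\zeta_{\Delta\phi_v})$ contributes a pole of order $k$ or more to $a_{mk+l}$, where $0\le l<m$. So the coefficient of $z^{-k}$ in $a_{mk+l}$ is $\bar a_km^{-2k}$ times the coefficient of $s^l$ in $b_0|_{z=0}$. The case $k=0$ identifies this last coefficient as $a_l(\zeta)$. Hence, for every $\zeta$,
$$a_{mk+l}(q)=\bar a_k\,a_l(\zeta)\,(m^2z)^{-k}+O(z^{1-k})\qquad(0\le l<m).\tag{7}$$

Say that $\sum a_k(q)s^k\in1+s\mathbb A[[s]]$ *lifts* $\sum\bar a_ks^k$ if (7) holds for every $\zeta$. A product of lifts is a lift of the product. Indeed, a term $a_{mk_1+l_1}a'_{mk_2+l_2}$ of the coefficient of $s^{mk+l}$ can have a pole of order $k$ only if $k_1+k_2=k$ and $l_1+l_2=l$.

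By (2) and (6), the series
$$\sum_k\frac{s^k}{(q)_k}\qquad\text{and}\qquad\sum_k\frac{(-1)^kq^{\binom k2}s^k}{(q)_k}$$
lift $e^s$ and $e^{-s}$. Since $\bar a_1$ is an integer, the quantum period $e^{-\bar a_1s}\sum\bar a_ks^k$ therefore has a lift $\sum g_k(q)s^k$. Put $A_k=(q)_k\,g_k$. By (6) and (7), $A_k$ has no poles at roots of unity and takes the stated values there. By (1), it lies in $\mathbb Z[q^{\pm1}]$.

**Proof of (c).** Let $A(s,q)=\sum A_k(q)s^k$. Part (b) says that, for $\zeta$ of order $m$ and any $h\ge1$,
$$A(s,\zeta)=A_{<m}(s,\zeta)\,\widehat G(s^m),\qquad A_{<mh}(s,\zeta)=A_{<m}(s,\zeta)\,\widehat G_{<h}(s^m).$$

Suppose that $m>1$ divides $p^r$, so that $\zeta^p$ has order $m/p$. At $q=\zeta$, both terms of
$$A(s,q)\,A_{<np^{r-1}}(s^p,q^p)-A(s^p,q^p)\,A_{<np^r}(s,q)\tag{8}$$
are equal to
$$A_{<m}(s,\zeta)\,A_{<m/p}(s^p,\zeta^p)\,\widehat G(s^m)\,\widehat G_{<np^r/m}(s^m).$$
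So every coefficient of (8) is divisible by $1+q+\cdots+q^{p^r-1}$ in $\mathbb Z[q^{\pm1}]$. Setting $q=1$ gives the first congruence.

The Laurent polynomial $A_{np^r}(q)-A_{np^{r-1}}(q^p)$ vanishes at the same roots of unity, since both of its terms equal $\alpha_{np^r/m}$ there. Setting $q=1$ gives the second congruence. ∎
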